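\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\bf The Exact Rate of Asymptotic Equivalence for\\
Nonparametric Generalized Linear Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of Le Cam's distance between a nonparametric generalized
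linear model and its accompanying Gaussian regression. The regression function
lies in a H\"older ball with exponent $\beta$ on $[0,1]^d$. For every $d\ge1$,
every $\beta>0$ and every non-Gaussian one-parameter exponential family, both
deficiencies are of exact order $\min\{1,n^{-(2\beta-d)/(4\beta+2d)}\}$. In
particular, asymptotic equivalence holds if and only if $\beta>d/2$. The upper
bound extends to regular families whose score has a moment of order greater than
four. The same exact order is obtained for multivariate density estimation and
Gaussian white noise. The proof rests on a Gaussian coupling for weighted sums of
independent variables, with an error that depends neither on the number of
summands nor on the dimension.
\end{abstract}

\section{Introduction}

Le Cam's distance $\Delta$ measures what can be lost, in decision problems with
bounded loss, when one experiment is replaced by another. Brown and Low \cite{BL}
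and Nussbaum \cite{N} proved that it tends to zero between Gaussian white noise
and, respectively, Gaussian regression and density estimation on the unit
interval. Grama and Nussbaum \cite{GN1} obtained the corresponding result for
regression in an exponential family, over H\"older balls with exponent
$\beta>\frac12$. For $\frac12<\beta<1$ their main theorem gives
\begin{equation}\label{old}
\Delta^2=O\Big(n^{-\frac{2\beta-1}{2\beta+1}}(\log n)^{\frac{14\beta+5}{2\beta+1}}\Big).
\end{equation}
In \cite{GN2} they extended the equivalence to regular parametric families.
Counterexamples at $\beta=\frac12$ are due to Brown and Zhang \cite{BZ}.

The exact order of $\Delta$ has been found for Poisson processes and density
estimation on $[0,1]$ with $\frac12<\beta\le1$. There the construction of Brown,
Carter, Low and Zhang \cite{BCLZ} gives \eqref{old} without the logarithm. Ray and
Schmidt-Hieber \cite{RS} proved a matching lower bound and also treated small
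densities. Both upper bounds depend on the Haar basis, and it is pointed out in
\cite{RS} that other methods are needed for $\beta>1$ and for dimension $d>1$,
where the expected threshold is $\beta>d/2$. For regression with Gaussian errors
the multivariate theory was developed by Rei{\ss} \cite{R}.

The aim of this paper is to settle the non-Gaussian problem for all $\beta$ and
$d$. Let the observations $X_i$ be independent, with laws in an exponential family
and canonical parameters $f(t_i)$, where the $t_i$ are $n$ evenly spread points of
$[0,1]^d$. The accompanying Gaussian model is
\[
Y_i=\Gamma(f(t_i))+\varepsilon_i ,
\]
where $\Gamma'=\sqrt I$, $I$ is the Fisher information, and the $\varepsilon_i$
are independent standard normal. We prove that, unless the family is itself a
Gaussian shift, the deficiency of either model with respect to the other is of
exact order $\min(1,r_n)$, where
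\begin{equation}\label{rate}
r_n=n^{-\frac{2\beta-d}{2(2\beta+d)}} .
\end{equation}
The result and its extensions relate to earlier work as follows.

\begin{description}
\item[{[A]}] For $d=1$ we remove the logarithm from \eqref{old}, extend the bound
to all $\beta>\frac12$, and show that it is attained in every non-Gaussian
exponential family. For $d\ge2$ even the convergence $\Delta\to0$ on the range
$\beta>d/2$ appears to be new.

\item[{[B]}] The upper bound needs no exponential structure. It holds for smooth
identifiable families whose score has a moment of order greater than $4$.
Convergence to zero needs only a moment of order greater than $2+d/\beta$. For
$d=1$ the order required in \cite{GN2} is greater than $2(2\beta+1)/(2\beta-1)$.

\item[{[C]}] The same exact order holds for density estimation on $[0,1]^d$ and
Gaussian white noise. For densities bounded away from zero, this settles both
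cases left open in \cite{RS}.
\end{description}

The plan of the proof is that of \cite{N,GN1}: we couple likelihood processes on
small cells, multiply over the cells, and remove the localization by a preliminary
estimator. The Hungarian construction is replaced by Theorem \ref{T:coupling}.
It couples independent variables $U_i$ with normal variables $Z_i$ so that
$\sum_i g(t_i)(U_i-Z_i)$ is bounded in $L^p$ by a constant times the norm of $g$,
in any Hilbert space of functions with uniformly bounded point evaluations. A
Sobolev space of order slightly above $d/2$ is such a space, and no wavelet basis
is needed.

To avoid the logarithm that comes from estimation in the uniform norm, we localize
on each cell separately and average over the estimation error. The lower bound
follows the idea of \cite{RS} of comparing Bayes risks under an asymmetric product
prior. We compute these risks from the Hellinger transform, which covers lattice
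and continuous families together.

\section{Background}

\subsection{Regular families and exponential families}\label{S:fam}

Let $\Theta_0$ be a compact interval with nonempty interior. Fix $A\ge1$,
$\kappa\in(0,1]$ and $q>2+2\kappa$. Consider a family
$\{P_\theta:\theta\in\Theta_0\}$ on a standard Borel space, with root densities
$s_\theta\in L^2(\mu)$. We call it \emph{regular with weight} $w\in(0,1]$ if there
are functions $\ell_\theta$ (the scores) such that, for all
$\theta,\theta'\in\Theta_0$,
\begin{align}
&\|s_{\theta'}-s_\theta-\tfrac12(\theta'-\theta)\ell_\theta s_\theta\|_{L^2(\mu)}
 \le A\sqrt w\,|\theta'-\theta|^{1+\kappa},\tag{R1}\\
&\E_\theta\big(\ell_\theta^2+|\ell_\theta|^q\big)\le Aw,\tag{R2}\\
&\|s_{\theta'}-s_\theta\|^2_{L^2(\mu)}\ge w(\theta'-\theta)^2/A.\tag{R3}
\end{align}
In regression $w=1$. Small weights will serve to discretize Poisson processes. For
a single family satisfying (R1), condition (R3) holds with some $A$ as soon as the
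family is identifiable and has positive Fisher information.

These conditions give $\E_\theta\ell_\theta=0$ and $4w/A\le I(\theta)\le Aw$,
where $I(\theta)=\E_\theta\ell_\theta^2$. Applying (R1) to $(\theta,\theta')$ and
to $(\theta',\theta)$ shows that
$|\sqrt{I(\theta')}-\sqrt{I(\theta)}|\le4A\sqrt w|\theta'-\theta|^\kappa$. Hence
any function $\Gamma$ with $\Gamma'=\sqrt I$ satisfies
\begin{equation}\label{Gamma}
|\Gamma(\theta')-\Gamma(\theta)-\sqrt{I(\theta)}(\theta'-\theta)|
\le4A\sqrt w\,|\theta'-\theta|^{1+\kappa}.
\end{equation}
Write $H^2(P,P')=\int(\sqrt{dP}-\sqrt{dP'})^2$. Since $w\le1$ and $\Theta_0$ is
bounded,
\begin{equation}\label{twosided}
H^2(P_\theta,P_{\theta'})\asymp
H^2\big(N(\Gamma(\theta),1),N(\Gamma(\theta'),1)\big)\asymp w(\theta-\theta')^2,
\end{equation}
with constants that do not depend on $w$.

An \emph{exponential family with weight} $w$ is a family of laws on the real line
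of the form
\begin{equation}\label{expfam}
P_\theta(dx)=\exp\{\theta x-wV(\theta)\}\,\mu(dx),\qquad\theta\in\Theta,
\end{equation}
where $\Theta\supset\Theta_0$ is an open interval and $V''>0$. For $w=1$ this is
the general canonical family, reduced to its sufficient statistic. The score is
$\ell_\theta=x-wV'(\theta)$. Its cumulants of order $l\ge2$ are $wV^{(l)}(\theta)$,
so all its even moments are $O(w)$. Moreover
\[
\partial_\theta^2s_\theta=\big(\tfrac14\ell_\theta^2-\tfrac12wV''(\theta)\big)s_\theta,
\qquad
\int s_\theta s_{\theta'}\,d\mu
=e^{-w[V(\theta)/2+V(\theta')/2-V((\theta+\theta')/2)]}.
\]
Thus (R1)--(R3) hold with $\kappa=1$, $q=6$ and $A$ depending only on $V$ and
$\Theta_0$. The function $V$ is analytic, and it is quadratic exactly when the
family is a Gaussian shift.

\subsection{Basic facts on statistical equivalence}

Let $\|P-P'\|=\sup_B|P(B)-P'(B)|$. For experiments $\cE=\{P_f\}$ and $\cG=\{G_f\}$
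the deficiency is $\delta(\cE,\cG)=\inf_K\sup_f\|KP_f-G_f\|$, the infimum being
over Markov kernels. Le Cam's distance $\Delta$ is the larger of the two
deficiencies. We use the triangle inequality for $\delta$ and the following
standard facts.

First, $\|P-P'\|\le H(P,P')$. Markov kernels do not increase $H$, and $H^2$ is
subadditive over products. Second, for any prior on a finite parameter set and any
loss with values in $[0,1]$,
\begin{equation}\label{bayes}
\delta(\cE,\cG)\ge(\text{Bayes risk in }\cE)-(\text{Bayes risk in }\cG).
\end{equation}

Third, let $X\sim P$ and $Y\sim G$ be defined on one probability space, and let
$K$ be the conditional law of $Y$ given $X$. For any densities $L_1=dP'/dP$ and
$L_2=dG'/dG$,
\begin{equation}\label{couple}
H^2(KP',G')\le\E\big(\sqrt{L_1(X)}-\sqrt{L_2(Y)}\big)^2 .
\end{equation}
Indeed, $KP'$ and $G'$ are the laws of $Y$ under $L_1(X)\cdot\PP$ and
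$L_2(Y)\cdot\PP$. The same bound holds in the opposite direction.

\subsection{A dimension-free strong approximation}

For a random variable, $\|\cdot\|_p$ denotes the $L^p$ norm.

\begin{theorem}\label{T:coupling}
Let $p\ge2$. Let $U_1,\dots,U_\nu$ be independent centered random variables with
variances $\sigma_i^2>0$ and $\E|U_i|^{2p}\le C_*\sigma_i^2$. Let
$v_1,\dots,v_\nu$ be vectors of norm at most $1$ in a real Hilbert space
$\mathbb H$. Then $(U_i)$ can be coupled with independent variables
$Z_i\sim N(0,\sigma_i^2)$ so that
\[
\Big\|\sum_{i=1}^\nu\ip{g}{v_i}(U_i-Z_i)\Big\|_p\le C\|g\|_{\mathbb H}
\qquad\text{for all }g\in\mathbb H .
\]
The constant $C$ depends only on $p$ and $C_*$.
\end{theorem}

The proof is in Section \ref{S:coupling}. It uses a martingale embedding in the
manner of Eldan, Mikulincer and Zhai \cite{EMZ}, and the exchangeable pair
expansion of Bonis \cite{B}. The closest result is that of Ruan \cite{Ruan}, who
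combines these two devices and works with the same martingale \eqref{M}; see also
the work cited there. His theorem bounds in $L^2$ the coordinates of the error in
an eigenbasis of the covariance. We need a bound in every direction, and for some
$p>2$. The additional step is to enlarge the Gram matrix of the $v_i$ until it
dominates, up to constants, its own entrywise powers.

\section{Main results}

\subsection{Notation and formulation of the problem}\label{S:not}

Let $d\ge1$ and $\beta,L>0$, and let $\beta_0$ be the largest integer less than
$\beta$. For a function $f$ on $[0,1]^d$, let $[f]_\beta$ be the largest H\"older
constant, with exponent $\beta-\beta_0$, of its partial derivatives of order
$\beta_0$. Put $\|f\|_\beta=\|f\|_\infty+[f]_\beta$; this is equivalent to the
usual H\"older norm. The parameter set is
\[
\Sigma=\{f:[0,1]^d\to\Theta_0\ :\ [f]_\beta\le L\}.
\]

A design consists of finitely many points $t_i\in[0,1]^d$ with weights
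$w_i\in(0,1]$, $i\in\cI$. Put $w(Q)=\sum_{t_i\in Q}w_i$. We assume that, for some
sequence $\gamma_n=o(n^{-1/(2\beta+d)})$,
\begin{equation}\tag{D}
n|Q|/A\le w(Q)\le An|Q|
\end{equation}
for all axis-parallel cubes $Q\subset[0,1]^d$ of side at least $\gamma_n$, with any
part of their boundary included. The uniform grid of $n$ points with unit weights
satisfies (D). So does, with probability tending to one, an i.i.d.\ design whose
density is bounded above and below.

For each $i$ let $\{P_{i,\theta}\}$ be regular with weight $w_i$. Let $I_i$ be its
Fisher information and let $\Gamma_i'=\sqrt{I_i}$. We compare the experiments
generated by independent observations
\[
\cE^n:\ X_i\sim P_{i,f(t_i)},\qquad\qquad
\cY^n:\ Y_i\sim N\big(\Gamma_i(f(t_i)),1\big),\qquad i\in\cI,\ f\in\Sigma .
\]

Set $k=\lceil n^{1/(2\beta+d)}\rceil$, $m=k^d$ and $N=n/m$. Then
\begin{equation}\label{scales}
N\le k^{2\beta},\qquad N\asymp k^{2\beta},\qquad m/N\asymp r_n^2 .
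\end{equation}
Partition $[0,1]^d$ into $m$ cubes of side $1/k$, called \emph{cells}. For a cell
$Q$, write $g^Q$ for the restriction of $g$ to $Q$, rescaled to the unit cube. Write
$t_i^Q$ for the rescaled position of $t_i\in Q$. For $f,g\in\Sigma$ put
\[
R_Q(f,g)=1+\sqrt N\,\|(f-g)^Q\|_\beta .
\]

All statements below are for $n$ large enough. Constants, and the threshold for
$n$, depend only on $d,\beta,L,\Theta_0,A,\kappa,q,(\gamma_n)$, and on $V$ where it
occurs. In particular they are uniform over designs satisfying (D).

\subsection{Global experiments}

\begin{theorem}\label{T:upper}
Under {\rm(R1)--(R3)} and {\rm(D)},
\[
\Delta(\cE^n,\cY^n)\le C\,n^{-\frac{2\beta\kappa-d}{2(2\beta+d)}} .
\]
Thus the experiments are asymptotically equivalent if $\kappa>d/(2\beta)$, and
$\Delta(\cE^n,\cY^n)\le Cr_n$ if $\kappa=1$.
\end{theorem}

\begin{theorem}\label{T:exact}
Assume {\rm(D)}. Let $\{P_{i,\theta}\}$ be exponential families \eqref{expfam} with
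weights $w_i$ and a common function $V$ that is not quadratic. Then, for every
$d\ge1$ and $\beta>0$,
\[
\delta(\cE^n,\cY^n)\asymp\delta(\cY^n,\cE^n)\asymp\min(1,r_n).
\]
If $\beta<d/2$, both deficiencies tend to $1$.
\end{theorem}

If $V$ is quadratic, the two experiments are exactly equivalent.

We turn to the continuous form. Take the grid
$\{1/n^{1/d},2/n^{1/d},\dots,1\}^d$, unit weights and a single exponential family,
with $\Gamma'=\sqrt{V''}$. Let $\cG^n$ be the experiment generated by
\begin{equation}\label{wn}
dY_t=\Gamma(f(t))\,dt+n^{-1/2}dW_t,\qquad t\in[0,1]^d .
\end{equation}

\begin{theorem}\label{T:wn}
Let $V$ be not quadratic. If $d=1$ and $\beta>\frac12$, then
\[
\delta(\cE^n,\cG^n)\asymp\delta(\cG^n,\cE^n)\asymp r_n .
\]
The same holds for $d\ge2$ and $\beta>d/2$ if $n^{1/d}$ is odd and $\Sigma$ is
restricted to functions with a periodic $C^\beta$ extension.
\end{theorem}

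The case $d=1$ is the setting of the main theorem of \cite{GN1}. The two extra
conditions for $d\ge2$ enter only through the Gaussian comparison of $\cY^n$ with
$\cG^n$, which we quote from \cite{R}.

\begin{remark}\rm
We claim the lower bound only for exponential families; a particular regular family
may have a faster rate. As in \cite{GN1}, the Markov kernels come from a coupling
and are not given in closed form.
\end{remark}

\section{Examples and applications}

\subsection{Regression models}

Theorem \ref{T:exact} applies to Poisson observations with mean $g(t_i)$, to
Bernoulli observations with mean $g(t_i)$, to centered normal observations with
variance $g(t_i)$, and to exponential observations with mean $g(t_i)$. The Gaussian
signals are, respectively,
\[
2\sqrt g,\qquad2\arcsin\sqrt g,\qquad2^{-1/2}\log g,\qquad\log g .
\]

Theorem \ref{T:upper} with $\kappa=1$ applies to the location model
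$X_i=f(t_i)+\xi_i$ if the error density $\pi$ satisfies
$(\sqrt\pi)''\in L^2(\mathbb R)$ and $\int|\pi'/\pi|^q\pi<\infty$ for some $q>4$.
This includes logistic and Cauchy errors.

\subsection{Application to the density model}

Fix $0<\lambda_0<1<\lambda_1$. Let the parameter $g$ range over the probability
densities on $[0,1]^d$ with $\lambda_0\le g\le\lambda_1$ and $[g]_\beta\le L$. Let
$\cD^n$ be generated by $n$ independent observations with density $g$, and $\cP^n$
by a Poisson process with intensity $ng$. Let $\mathcal W^n$ be generated by
$dY_t=2\sqrt{g(t)}\,dt+n^{-1/2}dW_t$, $t\in[0,1]^d$.

\begin{theorem}\label{T:density}
For every $d\ge1$ and $\beta>0$, both deficiencies between $\cD^n$ and
$\mathcal W^n$ are of exact order $\min(1,r_n)$. The same is true for $\cP^n$ and
$\mathcal W^n$.
\end{theorem}

\begin{proof}
Fix $n$. Divide $[0,1]^d$ into $\nu\ge n$ equal cubes with centers $t_i$, and put
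$w_i=n/\nu$. Replace $g$ by the step function $\bar g$ with values $g(t_i)$. This
changes the laws in $\cP^n$ and $\mathcal W^n$ by at most
$C\sqrt n\,\|\sqrt g-\sqrt{\bar g}\|_{L^2}$ in Hellinger distance, which tends to
zero uniformly in $g$ as $\nu\to\infty$.

After the replacement, the counts in the cubes and the integrals of $dY$ over the
cubes are sufficient. They generate $\cE^n$ and $\cY^n$ for the family
\eqref{expfam} with $V(\theta)=e^\theta$ and $f=\log g$. These functions $f$ lie in
a fixed H\"older ball, and (D) holds uniformly in $\nu$. The upper bound of Theorem
\ref{T:exact} therefore applies. Its lower bound is proved on the finite family
\eqref{fomega}. For $\theta_0=0$ and small $c_0$, the functions $e^{f_\omega}$
belong to our class of densities, so the lower bound applies as well. Letting
$\nu\to\infty$ proves the assertion for $\cP^n$.

It remains to show $\Delta(\cD^n,\cP^n)=o(\min(1,r_n))$. We argue as Low and Zhou
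\cite{LZ}. Let $n_\pm=n\pm4\sqrt{n\log n}$. Poisson tail bounds give
$\delta(\cP^{n_+},\cD^n)\le1/n$ and $\delta(\cD^n,\cP^{n_-})\le1/n$. Since thinning
reduces the intensity at no cost,
\[
\Delta(\cD^n,\cP^n)\le\delta(\cP^{n_-},\cP^{n_+})+1/n .
\]
Split the process in $\cP^{n_-}$ into two independent halves. From the first half
compute the projection estimator of $g$ on the functions that are polynomials of
degree $\beta_0$ on each cell, and truncate it to $[\lambda_0,\lambda_1]$. The
result $\hat g$ satisfies
$\E\|\hat g-g\|_{L^2}^2\le C(k^{-2\beta}+m/n)\le C/N$. Add to the second half an
independent Poisson process with intensity $(n_+-n_-)\hat g$.

The squared Hellinger distance between two Poisson processes is at most the squared
$L^2$ distance of their root intensities. Therefore
\[
\delta(\cP^{n_-},\cP^{n_+})^2
\le C\,\frac{(n_+-n_-)^2}{n}\sup_g\E\|\hat g-g\|_{L^2}^2\le C\,\frac{\log n}N .
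\]
By \eqref{scales}, this is $o(\min(1,r_n^2))$.
\end{proof}

\section{Local approximation}

\subsection{Construction of the coupling}\label{S:coupling}

We prove Theorem \ref{T:coupling}. In this subsection constants depend only on $p$
and $C_*$. We write $\preceq$ for the semidefinite order and $\circ$ for the
entrywise product of matrices. By Schur's theorem, entrywise multiplication by a
positive semidefinite matrix preserves $\preceq$.

Let $U'$ be an independent copy of $U=(U_i)$. Put
\[
D_i=U_i'-U_i,\qquad D_{ij}=D_i\mathbf 1\{|D_i|\le2^j\},\quad j\ge0 .
\]
These variables are symmetric, and $\E D_i^2=2\sigma_i^2$. The moment assumption
gives $\sigma_i\le C$ and $\E|D_i|^r\le C\sigma_i^2$ for $2\le r\le2p$.

\medskip\noindent\emph{Step 1: enlarging the Gram matrix.}
For $j\ge0$ and $l\ge1$ define $c_{jl}\in\mathbb R^\nu$ by
\begin{equation}\label{cjl}
\tfrac12\E D_{ij}^{\,l+1}-\sigma_i^2\mathbf 1\{l=1\}=2^{j(l-3)}\sigma_i^2\,c_{jl}(i).
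\end{equation}
The left side vanishes for even $l$. For odd $l\ge3$ it is at most
$2^{j(l-3)}\E D_i^4$. For $l=1$ its absolute value is
$\frac12\E D_i^2\mathbf 1\{|D_i|>2^j\}\le4^{-j}\E D_i^4$. Hence
$|c_{jl}(i)|\le C_0$ for a constant $C_0$.

Let $K=(\ip{v_i}{v_{i'}})$ be the Gram matrix, and set
\[
K_1=\frac13\Big(\mathrm{Id}+K+C_0^{-2}\sum_{j\ge0,\,l\ge1}2^{-j-l-1}c_{jl}c_{jl}^\top\Big).
\]
This matrix is positive definite, with entries in $[-1,1]$. Define $S$ by applying
the function $1-\sqrt{1-x}$ to each entry of $K_1$. The power series of this
function is $x/2+\cdots$, with nonnegative coefficients of sum one. Consequently
\[
S\succeq K_1/2,\qquad S_{ii}\le1,\qquad S\circ S=2S-K_1\preceq2S .
\]
By induction $S^{\circ(l+1)}\preceq2^lS$. Since
$c_{jl}c_{jl}^\top\preceq12C_0^22^{j+l}S$, we obtain
\begin{equation}\label{closure}
(c_{jl}c_{jl}^\top)\circ S^{\circ l}\preceq C\,2^j4^l\,S .
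\end{equation}

The vector $h=(\ip g{v_i})_i$ satisfies
$hh^\top\preceq\|g\|_{\mathbb H}^2K\preceq6\|g\|_{\mathbb H}^2S$. Thus $h=S^{1/2}u$
with $|u|\le\sqrt6\|g\|_{\mathbb H}$. Put
\[
\Omega=\operatorname{diag}(\sigma_i^2),\qquad\widetilde U=S^{1/2}U,\qquad
T=S^{1/2}\Omega S^{1/2}.
\]
It suffices to couple $U$ with a vector $G\sim N(0,T)$ so that
\begin{equation}\label{goal}
\|\ip u{\widetilde U-G}\|_p\le C|u|\qquad\text{for all }u\in\mathbb R^\nu,
\end{equation}
for then we can take $Z=S^{-1/2}G$.

\medskip\noindent\emph{Step 2: a bound for a conditional expectation.}
Let $B$ be a standard Brownian motion in $\mathbb R^\nu$, independent of $(U,U')$.
Define
\begin{equation}\label{M}
O_\tau=\tau\widetilde U+B_\tau,\qquad M_\tau=\E[\widetilde U-TB_\tau\mid O_\tau].
\end{equation}
We claim that, for $0<\tau\le4^{-j}$ and $z\in\mathbb R^\nu$,
\begin{equation}\label{Mbound}
\|\ip z{M_\tau}\|_p\le C\big(2^{-j}|T^{1/2}z|+2^{-j}|z|+2^{-5j/2}|Tz|\big).
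\end{equation}

Let $x=S^{1/2}z$ and $\zeta=S^{1/2}B_\tau\sim N(0,\tau S)$. Then
\begin{equation}\label{xz}
\sum_i\sigma_i^2x_i^2=|T^{1/2}z|^2,\qquad\max_i|x_i|\le|z|,\qquad
|S^{1/2}\Omega x|=|Tz| ,
\end{equation}
and $\ip z{M_\tau}=\E[\sum_ix_i(U_i-\sigma_i^2\zeta_i)\mid O_\tau]$.

Put $e_i(a)=\exp(a\zeta_i-a^2\tau S_{ii}/2)$. Given $(U,U')$, weighting the law of
$B_\tau$ by $e_i(D_i)$ shifts it by $\tau D_i$ times the $i$-th column of $S^{1/2}$.
This replaces $U_i$ by $U_i'$ in $O_\tau$. Exchanging $U_i$ and $U_i'$ then shows
that, for bounded measurable $F$,
\[
\E\big[F(O_\tau)D_{ij}\,e_i(D_{ij})\big]=-\E\big[F(O_\tau)D_{ij}\big].
\]
Also $\E[U_i\mid O_\tau]=-\E[D_i\mid O_\tau]$. It follows that
$\E[U_i-\sigma_i^2\zeta_i\mid O_\tau]=\E[\xi_i\mid O_\tau]$, where
\[
\xi_i=(D_{ij}-D_i)+\tfrac12D_{ij}\big(e_i(D_{ij})-1\big)-\sigma_i^2\zeta_i .
\]
By Jensen's inequality it is enough to bound $\|\sum_ix_i\xi_i\|_p$. We split
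$\xi_i$ into $\bar\xi_i=\E[\xi_i\mid\zeta]$ and $\xi_i-\bar\xi_i$.

We have $|D_i-D_{ij}|\le2^{-j}D_i^2$, and $\|e_i(a)-1\|_p\le C|a|\sqrt\tau$ when
$a^2\tau\le1$. So for fixed $D_i$, the $L^p$ norm of $\xi_i$ with respect to $\zeta$
is at most $C2^{-j}(D_i^2+\sigma_i^2)$. Integrating over $D_i$, with Minkowski's
inequality for the second bound, gives
\[
\E|\xi_i|^p\le C2^{-jp}\sigma_i^2,\qquad
\big\|\E[\xi_i^2\mid\zeta]\big\|_{p/2}\le C4^{-j}\sigma_i^2 .
\]
Given $\zeta$, the $\xi_i$ are independent. Rosenthal's inequality \cite{HH},
applied conditionally, and \eqref{xz} yield
\begin{align}
\Big\|\sum_ix_i(\xi_i-\bar\xi_i)\Big\|_p
&\le C2^{-j}\Big\{\Big(\sum_i\sigma_i^2x_i^2\Big)^{1/2}
+\Big(\sum_i\sigma_i^2|x_i|^p\Big)^{1/p}\Big\}\notag\\
&\le C2^{-j}\big(|T^{1/2}z|+|z|\big).\label{ros}
\end{align}

For $\bar\xi_i$ we use the Hermite expansion
$e_i(a)=\sum_{l\ge0}a^l\zeta_i^{[l]}/l!$. Here $\zeta_i^{[l]}$ is the $l$-th Wick
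power of $\zeta_i$, and $\E\zeta_i^{[l]}\zeta_{i'}^{[l]}=l!\,(\tau S_{ii'})^l$.
By \eqref{cjl},
\[
\sum_ix_i\bar\xi_i=\sum_{l\ge1}\Phi_l,\qquad
\Phi_l=\frac{2^{j(l-3)}}{l!}\sum_i\sigma_i^2x_i\,c_{jl}(i)\,\zeta_i^{[l]} .
\]
Using $\tau\le4^{-j}$, \eqref{closure} and \eqref{xz}, we find
\[
\E\Phi_l^2=\frac{4^{j(l-3)}\tau^l}{l!}\,
(\Omega x)^\top\big[(c_{jl}c_{jl}^\top)\circ S^{\circ l}\big]\Omega x
\le C\,2^{-5j}\,\frac{4^l}{l!}\,|Tz|^2 .
\]
As $\Phi_l$ lies in the $l$-th Gaussian chaos, hypercontractivity \cite{J} gives
$\|\Phi_l\|_p\le(p-1)^{l/2}\|\Phi_l\|_2$. Summation over $l$ bounds
$\|\sum_ix_i\bar\xi_i\|_p$ by $C2^{-5j/2}|Tz|$. Together with \eqref{ros} this
proves \eqref{Mbound}.

\medskip\noindent\emph{Step 3: the coupling.}
The endpoint $O_\tau$ is sufficient for $U$ given the path of $O$ on $[0,\tau]$.
Hence $\mu_\tau=\E[\widetilde U\mid O_\tau]$ is a martingale in the filtration of
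$O$, with $\mu_0=0$. By the innovation theorem \cite{LS},
$W_\tau=O_\tau-\int_0^\tau\mu_s\,ds$ is a standard Brownian motion in this
filtration. Since $M_\tau=(\mathrm{Id}+\tau T)\mu_\tau-TO_\tau$, we have
\[
dM_\tau=(\mathrm{Id}+\tau T)\,d\mu_\tau-T\,dW_\tau .
\]
Thus $M$ is a martingale, and
\[
\mu_1=G_1+\int_0^1(\mathrm{Id}+\tau T)^{-1}dM_\tau,\qquad
G_1=\int_0^1(\mathrm{Id}+\tau T)^{-1}T\,dW_\tau .
\]
The vector $G_1$ is normal with covariance $T-T(\mathrm{Id}+T)^{-1}$. Take an
independent $G_2\sim N(0,T(\mathrm{Id}+T)^{-1})$ and set $G=G_1+G_2$. Then
$G\sim N(0,T)$. Since $\widetilde U-\mu_1=\E[B_1\mid O_1]-B_1$,
\[
\ip u{\widetilde U-G}=\ip u{\E[B_1\mid O_1]-B_1-G_2}+\int_0^1\ip{z_\tau}{dM_\tau},
\qquad z_\tau=(\mathrm{Id}+\tau T)^{-1}u .
\]
The first term on the right has $L^p$ norm at most $C|u|$.

Put $\tau_j=4^{-j}$ and let $\Delta_j$ be the part of the last integral over
$[\tau_{j+1},\tau_j]$. Integration by parts gives
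\[
\Delta_j=\ip{z_{\tau_j}}{M_{\tau_j}}-\ip{z_{\tau_{j+1}}}{M_{\tau_{j+1}}}
-\int_{\tau_{j+1}}^{\tau_j}\ip{\tau\dot z_\tau}{M_\tau}\,\frac{d\tau}\tau .
\]
On this interval, each coordinate of $z_\tau$ and of $\tau\dot z_\tau$ in an
eigenbasis of $T$ is at most four times that of $z_{\tau_j}$ in absolute value.
Also $|z_{\tau_j}|\le|u|$ and $|Tz_{\tau_j}|\le4^j|u|$. So \eqref{Mbound} implies
\[
\|\Delta_j\|_p\le C\big(2^{-j}|T^{1/2}z_{\tau_j}|+2^{-j/2}|u|\big).
\]
The sum $\sum_j\tau_j\lambda/(1+\tau_j\lambda)^2$ is bounded uniformly in
$\lambda>0$. Hence $\sum_j4^{-j}|T^{1/2}z_{\tau_j}|^2\le C|u|^2$. The $\Delta_j$,
in decreasing order of $j$, are martingale differences. Burkholder's inequality
\cite{HH} and Minkowski's inequality now give
\[
\Big\|\sum_j\Delta_j\Big\|_p^2\le C\sum_j\|\Delta_j\|_p^2\le C|u|^2 .
\]
This proves \eqref{goal} and Theorem \ref{T:coupling}.\qed

\subsection{Bounds for the Hellinger distance}

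Let $J$ be a fixed integer, to be chosen in Section \ref{S:glob}. Divide each cell
into $J^d$ equal \emph{subcells}. For large $n$, condition (D) applies to them.

\begin{proposition}\label{P:local}
Let $\beta>d/2$ and $f_0\in\Sigma$. Let $\cJ\subset\cI$ be a set of indices whose
points lie in one subcell of a cell $Q$. Let $P_f$ and $G_f$ be the laws of
$(X_i)_{i\in\cJ}$ and $(Y_i)_{i\in\cJ}$. There are Markov kernels $K$ and $K'$,
depending on $f_0$ but not on $f$, such that for all $f\in\Sigma$
\[
H^2(KP_f,G_f)+H^2(K'G_f,P_f)\le CN^{-\kappa}R^{C}\exp(CJ^{-d}R^2),\qquad
R=R_Q(f,f_0).
\]
The constant $C$ does not depend on $J$.
\end{proposition}

\begin{proof}
Put $\theta_i=f_0(t_i)$, $h_i=f(t_i)-\theta_i$ and $v=\sum_{i\in\cJ}w_ih_i^2$. Then
\begin{equation}\label{hv}
|h_i|\le RN^{-1/2},\qquad v\le AJ^{-d}R^2 .
\end{equation}
In this proof expectations are taken under $f_0$.

\smallskip\noindent\emph{The kernels.}
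Let $\ell_i$ be the score of $X_i$ at $\theta_i$. Set
\[
\Lambda=N^{\kappa/(q-2)},\qquad b=N^{(1-\kappa)/2},\qquad
U_i=\ell_i\mathbf 1\{|\ell_i|\le\Lambda\}-\E\,\ell_i\mathbf 1\{|\ell_i|\le\Lambda\},
\]
and $\sigma_i^2=\E U_i^2$. By (R2),
\begin{equation}\label{trunc}
|\sigma_i-\sqrt{I_i(\theta_i)}|\le\|U_i-\ell_i\|_2\le(Aw_iN^{-\kappa})^{1/2},
\end{equation}
so $\sigma_i^2\asymp w_i$.

There is $p>2$ with $2p\ge q$ and $\Lambda^{2p-q}\le b^{2p-2}$. If $q>4$, take
$p=q/2$. If $q\le4$, take $p$ slightly above $2$; this works because $q>2+2\kappa$
gives $\kappa(4-q)/(q-2)<1-\kappa$. By (R2) and H\"older's inequality,
\begin{equation}\label{mom}
\E|U_i|^r\le Cb^{r-2}\sigma_i^2,\qquad2\le r\le2p .
\end{equation}

Fix $s\in(d/2,\beta)$ and let $\mathbb H$ be the Sobolev space of order $s$ on the
unit cube. Point evaluations are uniformly bounded on $\mathbb H$, and
$\|g\|_{\mathbb H}\le C\|g\|_\beta$. Apply Theorem \ref{T:coupling} to the variables
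$U_i/b$, taking for $v_i$ a fixed multiple of the representer of evaluation at
$t_i^Q$. We obtain independent $Z_i\sim N(0,\sigma_i^2)$ such that, for all
$f\in\Sigma$,
\begin{equation}\label{hUZ}
\Big\|\sum_ih_i(U_i-Z_i)\Big\|_p\le Cb\,\|(f-f_0)^Q\|_\beta\le CRN^{-\kappa/2}.
\end{equation}
Realize $Z$ jointly with $(X_i)$, conditionally independent of it given $U$. Put
$Y_i=\Gamma_i(\theta_i)+Z_i/\sigma_i$. Let $K$ be the conditional law of $Y$ given
$X$, and $K'$ that of $X$ given $Y$.

\smallskip\noindent\emph{The bound.}
We have $\Lambda=N^{1/2-\eta}$ with $\eta>0$. If $R>N^\eta$, the assertion follows
from $H^2\le2\le2R^{1/\eta}N^{-\kappa}$. Assume therefore $R\le N^\eta$, so that
$|h_i|\Lambda\le1$ and $|h_iU_i|\le2$.

Put $p^*=p/(p-2)$ and $\psi_i(a)=\log\E e^{aU_i}$. For $|a|\Lambda\le p^*$, Taylor's
formula and \eqref{mom} give
\begin{equation}\label{psi}
0\le\psi_i(a)\le Cw_ia^2,\qquad|\psi_i(a)-\sigma_i^2a^2/2|\le Cbw_i|a|^3 .
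\end{equation}
Define
\[
L_1=\exp\sum_i\big(h_iU_i-\psi_i(h_i)\big),\qquad
L_2=\exp\sum_i\big(h_iZ_i-\sigma_i^2h_i^2/2\big),
\]
and the product measures $P'=L_1\cdot P_{f_0}$ and $G'=L_2\cdot G_{f_0}$.

The $i$-th factor of $P'$ has root density
$s_{i,\theta_i}\{1+h_iU_i/2+O(h_i^2U_i^2+w_ih_i^2)\}$. By (R1), \eqref{trunc} and
\eqref{mom}, its Hellinger distance from $P_{i,f(t_i)}$ is at most
\[
C\sqrt{w_i}\big(|h_i|^{1+\kappa}+|h_i|N^{-\kappa/2}+bh_i^2\big)
\le C\sqrt{w_i}\,|h_i|\,RN^{-\kappa/2}.
\]
The $i$-th factor of $G'$ is $N(\Gamma_i(\theta_i)+\sigma_ih_i,1)$. By \eqref{Gamma}
and \eqref{trunc}, its distance from $N(\Gamma_i(f(t_i)),1)$ obeys the same bound.
Hence
\begin{equation}\label{approx}
H^2(P',P_f)+H^2(G',G_f)\le CR^2N^{-\kappa}v .
\end{equation}

By \eqref{hUZ} and \eqref{psi},
\[
\|\log(L_1/L_2)\|_p\le CRN^{-\kappa/2}(1+v),\qquad\|L_1+L_2\|_{p^*}\le2e^{Cv}.
\]
Since $(\sqrt{L_1}-\sqrt{L_2})^2\le\frac18(L_1+L_2)\log^2(L_1/L_2)$, H\"older's
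inequality gives
\[
\E\big(\sqrt{L_1}-\sqrt{L_2}\big)^2\le CR^2N^{-\kappa}(1+v)^2e^{Cv}.
\]
By \eqref{couple}, this bounds both $H^2(KP',G')$ and $H^2(K'G',P')$. The
proposition follows from \eqref{approx}, the triangle inequality and \eqref{hv}.
\end{proof}

\section{Global approximation}

\subsection{The preliminary estimator}

For large $n$ each subcell has weight at least $3$. Since $w_i\le1$, we can split
$\cI$ into two sets $\cI'$ and $\cI''$, each carrying at least one third of the
weight of every subcell.

\begin{lemma}\label{L:est}
Let $\beta>d/2$, let $Q$ be a cell, and let $\cJ$ be the set of indices of $\cI'$,
or of $\cI''$, with $t_i\in Q$. There is $J_0=J_0(\beta,d)$ such that the following
holds for $J\ge J_0$. From either $(X_i)_{i\in\cJ}$ or $(Y_i)_{i\in\cJ}$ one can
construct an estimator $\hat f_Q$, with finitely many values in $\Sigma$, such that
\[
\sup_{f\in\Sigma}\E_f\exp\big\{c_1R_Q(f,\hat f_Q)^2\big\}\le C .
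\]
The constants $c_1>0$ and $C$ do not depend on $J$.
\end{lemma}

The construction is the test-based estimator of Birg\'e \cite{Bi}, with the bounded
test statistic of Baraud and Birg\'e \cite{BB}. We include the argument.

\begin{proof}
Let $s_{i,f}$ be the root density of the $i$-th observation under $f$, in the
experiment considered. Put $\rho^2(f,g)=\sum_{i\in\cJ}\|s_{i,f}-s_{i,g}\|^2$. We
first show that
\begin{equation}\label{rho}
\rho(f,g)\le C\sqrt N\|(f-g)^Q\|_\infty,\qquad R_Q(f,g)\le C(1+\rho(f,g)).
\end{equation}
The first inequality follows from \eqref{twosided} and (D).

For the second, let $u=\sqrt N(f-g)^Q$. By \eqref{scales}, $[u]_\beta\le2L$. So
$\|u-P\|_\infty\le C$ for a polynomial $P$ of degree at most $\beta_0$. As
$\|\nabla P\|_\infty\le C\|P\|_\infty$, we have $|P|\ge\|P\|_\infty/2$ on some cube
of side $\eta=\eta(\beta,d)$. If $J\ge4/\eta$, this cube contains at least
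$(\eta J/2)^d$ rescaled subcells. Their weight in $\cJ$ is at least
$(\eta/2)^dN/(3A)$. Now \eqref{twosided} gives $\|P\|_\infty\le C(1+\rho(f,g))$,
and \eqref{rho} follows.

Let $\mathcal N\subset\Sigma$ be a maximal set with mutual $\rho$-distances greater
than $1$. By \cite{KT}, a subset of $\{\|u\|_\beta\le x\}$ that is $c$-separated in
the uniform norm has at most $\exp\{C(1+x)^{d/\beta}\}$ elements. With \eqref{rho},
this shows that $\mathcal N$ is finite and that
\begin{equation}\label{entropy}
\#\{g'\in\mathcal N:\rho(g,g')\le x\}\le\exp\{C(1+x)^{d/\beta}\},\qquad g\in\mathcal N .
\end{equation}

For $g,g'\in\mathcal N$ let $T(g,g')$ be the sum over $i\in\cJ$ of the functions
$(s_{i,g'}-s_{i,g})/(s_{i,g'}+s_{i,g})$ evaluated at the observations, with
$0/0=0$. To bound one summand, write
\[
a=\tfrac12(s_{i,g'}+s_{i,g}),\qquad y=\tfrac12(s_{i,g'}-s_{i,g}),\qquad
e=s_{i,f}-s_{i,g}.
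\]
The summand is $y/a$. We have $|y|\le a$, $\int ya=0$ and
$|(y/a)s_{i,g}|\le2|y|$. Therefore
\[
\int\frac ya\,s_{i,g}^2=\int\Big(ya-2y^2+\frac{y^3}a\Big)\le-\|y\|^2,
\]
and so
\[
\E_f\frac ya\le-\|y\|^2+4\|y\|\|e\|+\|e\|^2,\qquad
\E_f\frac{y^2}{a^2}\le(2\|y\|+\|e\|)^2 .
\]
Choose $g\in\mathcal N$ with $\rho(f,g)\le1$, and suppose $\rho=\rho(g,g')\ge20$.
Summing over $i$ and using the Cauchy--Schwarz inequality, we get
\[
\E_fT(g,g')\le-\rho^2/4+2\rho+1\le-\rho^2/8,\qquad
\operatorname{Var}_fT(g,g')\le(\rho+1)^2 .
\]
The summands are bounded by $1$, so Bernstein's inequality gives
$\PP_f(T(g,g')\ge0)\le e^{-c\rho^2}$.

For $g_1\in\mathcal N$ put
$D(g_1)=\max\{\rho(g_1,g'):g'\in\mathcal N,\ T(g_1,g')\ge0\}$. Let $\hat f_Q$ be
the first minimizer of $D$ in a fixed ordering of $\mathcal N$. As $T$ is
antisymmetric, $\rho(g,\hat f_Q)\le\max\{D(g),D(\hat f_Q)\}=D(g)$. Since
$d/\beta<2$, the union bound and \eqref{entropy} give
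$\PP_f(D(g)>x)\le Ce^{-cx^2}$ for all $x>0$. The lemma now follows from \eqref{rho}.
\end{proof}

\subsection{Proof of global equivalence}\label{S:glob}

We prove Theorem \ref{T:upper}. The assertion is trivial if $2\beta\kappa\le d$, so
we may assume $\beta>d/2$. Choose $J\ge J_0$ so large that the coefficient
$CJ^{-d}$ in the exponent in Proposition \ref{P:local} is at most $c_1/2$. This is
possible because neither $C$ nor $c_1$ depends on $J$.

Let $\mathcal F^n$ be the experiment generated by $(X_i)_{i\in\cI'}$ and
$(Y_i)_{i\in\cI''}$. To pass from $\cE^n$ to $\mathcal F^n$, keep
$(X_i)_{i\in\cI'}$ and compute from it the estimators $\hat f_Q$. In each subcell of
each cell $Q$, apply the kernel $K$ of Proposition \ref{P:local}, with
$f_0=\hat f_Q$, to the observations indexed by $\cI''$. Randomize independently in
different subcells. The estimators take finitely many values, so this defines a
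Markov kernel.

The resulting law and the target law have the same marginal on the retained
observations. Given these observations, both are products over the subcells. Their
squared Hellinger distance is therefore at most
\[
\sum_QJ^dCN^{-\kappa}\,
\E_f\Big[R_Q(f,\hat f_Q)^C\exp\{c_1R_Q(f,\hat f_Q)^2/2\}\Big]\le CmN^{-\kappa},
\]
by Lemma \ref{L:est}. The kernels $K'$ give the same bound in the opposite
direction. Hence $\Delta^2(\cE^n,\mathcal F^n)\le CmN^{-\kappa}$.

Next keep $(Y_i)_{i\in\cI''}$, compute the estimators from it, and transform the
observations indexed by $\cI'$. The same argument gives
$\Delta^2(\mathcal F^n,\cY^n)\le CmN^{-\kappa}$. Since
$mN^{-\kappa}\asymp n^{(d-2\beta\kappa)/(2\beta+d)}$, the theorem is proved.\qed

\section{Lower bounds}

\subsection{The Bayes risk on one cell}

We work under the assumptions of Theorem \ref{T:exact}. Since $V$ is analytic and
not quadratic, there is an interior point $\theta_0$ of $\Theta_0$ with
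$V'''(\theta_0)\ne0$. Fix a smooth function $\varphi$, compactly supported in
$(0,1)^d$, such that
\[
\int\varphi=0,\qquad\int\varphi_+^3>A^2\int\varphi_-^3 .
\]
A tall narrow positive bump together with a shallow negative one will do. Let
$\varphi_Q$ be its copy rescaled to the cell $Q$. For $\omega\in\{0,1\}^m$ define
$f_\omega$ by
\begin{equation}\label{fomega}
V'(f_\omega)=V'(\theta_0)+c_0N^{-1/2}\sum_Q\omega_Q\varphi_Q .
\end{equation}
By \eqref{scales}, all $f_\omega$ belong to $\Sigma$ if the constant $c_0>0$ is
small enough.

Let the $\omega_Q$ be independent, taking the values $0$ and $1$ with probabilities
$\pi_0$ and $\pi_1$. We take $\alpha=\log(\pi_1/\pi_0)\in\{-1,1\}$. Let $p_Q$ and
$p_Q'$ be the Bayes error probabilities for $\omega_Q$ in $\cE^n$ and in $\cY^n$.

\begin{lemma}\label{L:cell}
There is $c>0$ such that, for all cells $Q$,
\[
\alpha\operatorname{sign}\big(V'''(\theta_0)\big)\,(p_Q-p_Q')\ge cN^{-1/2}.
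\]
\end{lemma}

\begin{proof}
All sums are over $t_i\in Q$, and all estimates are uniform in $Q$. When
$\omega_Q=1$ we have $f_\omega(t_i)=\theta_0+h_i$, where
\[
h_i=\frac{c_0\varphi(t_i^Q)}{V''(\theta_0)\sqrt N}+O(N^{-1}).
\]
Put
\[
s^2=\sum_i\big(\Gamma_i(\theta_0+h_i)-\Gamma_i(\theta_0)\big)^2,\qquad
\chi=V'''(\theta_0)\sum_iw_ih_i^3 .
\]
By (D), for each continuous $F\ge0$ the sum $N^{-1}\sum_iw_iF(t_i^Q)$ lies between
$A^{-1}\int F-o(1)$ and $A\int F+o(1)$. Therefore $s\asymp1$ and
$|\chi|\asymp N^{-1/2}$, and $\chi$ has the sign of $V'''(\theta_0)$. As
$\Gamma_i'=\sqrt{w_iV''}$, Taylor's formula gives
\begin{equation}\label{s2}
s^2=V''(\theta_0)\sum_iw_ih_i^2+\chi/2+O(N^{-1}).
\end{equation}

Let $\mathcal L$ be the likelihood ratio of $\omega_Q=1$ to $\omega_Q=0$ in $\cE^n$.
Put $z=\frac12+\ii y$ and $\Psi(y)=\E_0\mathcal L^z$. From the identity
$\min(1,e^x)=(2\pi)^{-1}\int e^{zx}|z|^{-2}dy$ we obtain
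\begin{equation}\label{fourier}
p_Q=\E_0\min(\pi_0,\pi_1\mathcal L)
=\frac{\sqrt{\pi_0\pi_1}}{2\pi}\int_{\mathbb R}e^{\ii\alpha y}\,\Psi(y)\,\frac{dy}{|z|^2}.
\end{equation}
The same formula gives $p_Q'$ if $\Psi(y)$ is replaced by $e^{-s^2|z|^2/2}$.

Let $|y|\le c_2\sqrt N$, with $c_2$ small. Expand $V$ in a complex neighborhood of
$\theta_0$, and use \eqref{s2} and $z(z-1)=-|z|^2$. This gives
\begin{align*}
\Psi(y)&=\exp\sum_iw_i\big\{V(\theta_0+zh_i)-zV(\theta_0+h_i)-(1-z)V(\theta_0)\big\}\\
&=\exp\big\{-s^2|z|^2/2-\ii\chi y|z|^2/6+O(|z|^4/N)\big\}.
\end{align*}
For small $c_2$ the last two terms in the exponent have total modulus at most
$s^2|z|^2/4$. Hence
\begin{equation}\label{expansion}
\Psi(y)=e^{-s^2|z|^2/2}\big(1-\ii\chi y|z|^2/6\big)
+O\big(N^{-1}|z|^6e^{-s^2|z|^2/4}\big).
\end{equation}

We claim that the range $|y|>c_2\sqrt N$ contributes $o(N^{-1/2})$ to
\eqref{fourier}. The $i$-th factor of $\Psi(y)$ is bounded in modulus by the modulus
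of the characteristic function of $P_{i,\theta_0+h_i/2}$ at $yh_i$. This is at most
$1$. It is also at most $\exp(-cw_iy^2h_i^2)$ when $|yh_i|\le x_0$, for some fixed
$x_0>0$.

Fix $C_2>c_2$. The function $\varphi$ takes all small positive values, so there is a
cube on which it is bounded away from zero and as small as we wish. We can thus
choose a cube, depending on $C_2$, such that $c(C_2)\le|yh_i|\le x_0$ whenever
$t_i^Q$ lies in it and $c_2\le|y|/\sqrt N\le C_2$. By (D), these points have total
weight of order $N$. So $|\Psi(y)|\le e^{-c'(C_2)N}$ on this range of $y$. The range
$|y|>C_2\sqrt N$ contributes at most $1/(C_2\sqrt N)$, because $|\Psi|\le1$. As
$C_2$ is arbitrary, the claim follows.

Inserting \eqref{expansion} into \eqref{fourier} and evaluating the Gaussian
integral, we find
\[
p_Q-p_Q'=\frac{\sqrt{\pi_0\pi_1}}{6\sqrt{2\pi}}\;\frac{\alpha\chi}{s^3}\,
\exp\Big(-\frac{s^2}8-\frac1{2s^2}\Big)+o(N^{-1/2}).
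\]
This proves the lemma.
\end{proof}

\subsection{Proof of the exact order}

The upper bound in Theorem \ref{T:exact} follows from Theorem \ref{T:upper} and
Section \ref{S:fam}.

For the lower bound, estimate $\omega$ under the loss
$\mathbf 1\{\#\{Q:\hat\omega_Q\ne\omega_Q\}>j\}$, where $j$ is an integer. The
$\omega_Q$ are independent under the posterior, so it is optimal to choose the more
probable value in each cell. The Bayes risks in $\cE^n$ and $\cY^n$ are therefore
$\PP(S>j)$ and $\PP(S'>j)$, where $S$ and $S'$ are sums of independent Bernoulli
variables with means $p_Q$ and $p_Q'$.

By Lemma \ref{L:cell}, we can choose $\alpha$ so that $p_Q\ge p_Q'+cN^{-1/2}$ for
all $Q$. Put $\eta=\min(cN^{-1/2},m^{-1/2})$. For $x\in[0,1]$ let $S_x$ be a sum of
independent Bernoulli variables with means $p_Q'+x\eta$. Let $S_x^Q$ be the same
sum without the term $Q$. Then
\[
\PP(S>j)-\PP(S'>j)\ge\PP(S_1>j)-\PP(S_0>j)=\eta\sum_Q\int_0^1\PP(S_x^Q=j)\,dx .
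\]
The mean of $S_x^Q$ is within $2\sqrt m$ of $\E S'$, and its variance is at most
$m/4$. So $|S_x^Q-\E S'|\le3\sqrt m$ with probability at least $3/4$. There are at
most $7\sqrt m$ integers $j$ in this range. For one of them,
\[
\PP(S>j)-\PP(S'>j)\ge\eta\sqrt m/10\ge c\min(1,r_n),
\]
by \eqref{scales}. By \eqref{bayes}, this is a lower bound for
$\delta(\cE^n,\cY^n)$. The opposite choice of $\alpha$ gives the same bound for
$\delta(\cY^n,\cE^n)$.

If $\beta<d/2$, then $|\E S-\E S'|/\sqrt m\ge c\sqrt{m/N}\to\infty$. Take $j$ midway
between the two means. By Chebyshev's inequality, the difference of the Bayes risks
then tends to $1$. Theorem \ref{T:exact} is proved.\qed

\subsection{Proof of the white noise form}

We prove Theorem \ref{T:wn}. The functions \eqref{fomega} are constant near the
boundary of the cube, so Theorem \ref{T:exact} also holds on the periodic part of
$\Sigma$. It therefore suffices to show that $\Delta(\cY^n,\cG^n)=o(r_n)$.

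For $d=1$, replace $\Gamma\circ f$ in \eqref{wn} by the step function equal to
$\Gamma(f(i/n))$ on $((i-1)/n,i/n]$, as in \cite{BL}. The resulting experiment is
equivalent to $\cY^n$ by sufficiency. Hence
$\Delta(\cY^n,\cG^n)\le Cn^{1/2-\min(\beta,1)}$, which is $o(r_n)$ for every
$\beta>\frac12$.

For $d\ge2$ we use the following result of \cite[Section 2.3]{R}. On the uniform
grid with $n^{1/d}$ odd, and over a ball of the periodic Sobolev space of order
$s>d/2$, the distance between Gaussian regression and white noise is
$O(n^{1/2-s/d})$. The functions $\Gamma\circ f$ lie in such a ball for every
$s<\beta$. Since $(2\beta-d)/(2d)>(2\beta-d)/(2(2\beta+d))$, the bound is $o(r_n)$
when $s$ is close enough to $\beta$.\qed

\end{document}
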